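\documentclass[11pt, reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathbb{R}^d}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ubd}{\overline{\dim}_{\textup{B}}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\fd}{\dim_{\mathrm{F}}}
\newcommand{\sd}{\dim_{\mathrm{S}}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\dist}{dist}

\title[Arithmetic flatness]{Arithmetic flatness and self-similar Salem sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

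\begin{document}

\begin{abstract}
A set is Salem if its Fourier and Hausdorff dimensions agree. Many random fractals are Salem, but it has not been known whether a self-similar set of non-integer dimension can be. We settle this problem in the line and the plane: if $d \leq 2$, then no self-similar set or measure in $\rd$ with dimension strictly between $0$ and $d$ is Salem. There is no separation condition and no assumption on the contraction ratios. The same holds in every dimension when the rotations generate a virtually abelian group. The proof adapts the quantitative flatness method of J.~M.~Fraser, replacing cuboids by Hilbert cubes and dual cuboids by Riesz products.

We also show that self-similar sets only just fail to be Salem. Among homogeneous systems of $N$ maps with the open set condition and a given dimension, the smallest gap between the two dimensions lies between constant multiples of $1/\log N$ and $\log\log N/\log N$. Further applications concern ergodic measures on self-affine sets and homogeneous Moran sets with boundedly many digits.
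\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and overview of paper}

If a compact set $X \subseteq \rd$ supports a probability measure $\mu$ with $|\widehat{\mu}(\xi)| = O(|\xi|^{-t/2})$ for some $t \leq d$, then $X$ has Hausdorff dimension at least $t$. The supremum of such $t$ is the \emph{Fourier dimension} $\fd X$, and $X$ is \emph{Salem} if $\fd X = \hd X$. Salem sets of non-integer dimension were first constructed randomly \cite{salem, kahane} and later by Diophantine approximation \cite{kaufman, fraserhambrook}. Very recently, deterministic examples were found among homogeneous Moran sets \cite{lsx, fwz}. These are built like self-similar sets, except that the pattern changes from one stage to the next. This paper concerns the question of whether the pattern can stay the same: \emph{can a self-similar set $X \subseteq \rd$ with $0<\hd X<d$ be Salem?} The endpoints are excluded because points and cubes are trivially both self-similar and Salem.

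Much is known about whether self-similar measures have any Fourier decay, see the survey \cite{sahlsten}. In the line, a complete absence of decay only occurs in situations governed by Pisot numbers \cite{lisahlsten, bremont, varjuyu}, and special parameters can make the decay arbitrarily slow \cite{bakerbanaji}. On the other hand, the Fourier dimension is positive for typical parameters \cite{shmerkinsolomyak, solomyak}. Far less is known about optimal decay. Banaji and Yu \cite{banajiyu} point out that no attractor of an iterated function system with non-integer dimension had been proved to be Salem. In the negative direction, R.~Fraser and Hambrook \cite{fraserhambrook} remark that the middle-$\delta$ Cantor sets are not Salem, but we know of no earlier obstruction which applies to general self-similar sets. Such an obstruction has to work without any arithmetic relation between the parameters, and it has to apply to every measure on the set, self-similar or not.

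Our main result answers the question in the line and the plane. We prove that if $d \in \{1,2\}$ and $X \subseteq \rd$ is \emph{any} self-similar set with $0<\hd X<d$, then
\[
\fd X < \hd X,
\]
see Corollary \ref{main}. The maps may overlap and may have different contraction ratios. For $d \geq 3$ we get the same conclusion whenever the orthogonal parts of the maps generate a virtually abelian group. We prove the corresponding statements for self-similar measures, and for ergodic measures on self-affine sets with commuting linear parts (see Theorem \ref{measures}).

Our starting point is the quantitative flatness framework of J.~M.~Fraser \cite{fraser}. Its guiding idea is that a measure which gives too much mass to a sequence of thin cuboids cannot have good Fourier decay, and that suitable cuboids can often be found for all measures on a given set by pigeonholing. In \cite[Section 5.1]{fraser} this is applied to the cylinders of self-affine sets to show that certain ergodic measures are not Salem. It needs the cylinders to be long and thin, and so it does not reach the self-similar case. Indeed, in the line every cuboid is an interval, and for an Ahlfors regular measure of dimension $s$ one only recovers Mitsis' bound $\fd \mu \leq 2s$ \cite{mitsis}.

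We show that self-similar sets are flat in a different sense. At scale $\rho$, a large share of the mass of any measure lies on translates of one cylinder, and the translations are subset sums of only $O(\log (1/\rho))$ vectors. That is, they are vertices of a projected cuboid of fairly low dimension. We prove a Knapp style estimate for such configurations (see Theorem \ref{knapp}) and deduce that they force a gap between the Fourier and Hausdorff dimensions (see Theorem \ref{obstruction}). The idea that arithmetic structure can play the role of a Knapp example is due to Hambrook and {\L}aba \cite{hambrooklaba}, who planted progressions in random Cantor sets in order to limit restriction estimates.

In the last section we study the size of the gap. We give an explicit lower bound for homogeneous Moran sets with boundedly many digits (see Theorem \ref{moran}), which shows that the unbounded digit sets in \cite{salem, lsx, fwz} cannot be avoided. We then show that homogeneous self-similar sets with many maps and typical translations are almost Salem (see Theorem \ref{typical}). Together these results determine the smallest gap for homogeneous systems of $N$ maps with the open set condition, up to a factor of order $\log \log N$ (see Corollary \ref{gap}). We do not resolve the case of general rotations in dimension $d \geq 3$, see Section \ref{sec:limits}.

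Standard facts from Fourier analysis and fractal geometry which we use without comment can be found in \cite{mattila, falconerbook}.

\section{Arithmetic flatness:~an abstract obstruction to Fourier decay}

\subsection{Key definitions and terminology}

All measures $\mu$ on $\rd$ in this paper are compactly supported Borel probability measures, and $\widehat{\mu}(\xi) = \int e^{-2\pi i \xi \cdot x} \, d\mu(x)$. The \emph{Fourier dimension} and \emph{Sobolev dimension} of $\mu$ are
\[
\fd \mu = \sup\Big\{ t>0 : \sup_{\xi} |\xi|^t |\widehat{\mu}(\xi)|^2 < \infty \Big\}, \qquad
\sd \mu = \sup\Big\{ t>0 : \int |\widehat{\mu}(\xi)|^2 |\xi|^{t-d} \, d\xi< \infty \Big\},
\]
where $\sup \emptyset = 0$. With $\hd \mu = \inf\{\hd E : \mu(E)>0\}$, we have
\[
\min\{\fd \mu, d\} \leq \min\{\sd \mu, d\} \leq \hd \mu,
\]
and $\mu$ is \emph{Salem} if all three are equal. For compact $X$, the number $\fd X$ is the supremum of $\min\{\fd \mu, d\}$ over all $\mu$ supported in $X$.

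For a non-empty bounded set $Y$, let $N_\delta(Y)$ be the least number of sets of diameter at most $\delta$ which cover $Y$. The \emph{upper box dimension} $\ubd Y$ is the infimum of those $s$ for which $N_\delta(Y) \lesssim \delta^{-s}$ for all $\delta \in (0,1]$. Here $a \lesssim b$ means that $a \leq Cb$ for a constant $C$. Unless we say otherwise, $C$ may depend on the set or measure and on fixed exponents, but never on a scale or on the index of a sequence.

The following sets take the place of the cuboids in \cite{fraser}. In additive combinatorics they are known as Hilbert cubes.

\begin{defn}
An \textbf{arithmetic cuboid of rank $n$} is a set of the form
\[
P = \big\{ z + \eps_1 v_1 + \cdots + \eps_n v_n \ : \ \eps_1, \dots, \eps_n \in \{0,1\} \big\}
\]
where $z, v_1, \dots, v_n \in \rd$. We call $v_1, \dots, v_n$ the generators of $P$.
\end{defn}

The generators are arbitrary: they may be repeated, and they may satisfy any exact or approximate linear relations. This is what will allow us to ignore overlaps. We measure how much $\mu$ resonates with $P$ at scale $\delta$ by the energy
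\[
\En_\mu(P,\delta) = (\mu \times \mu) \big( \{ (x,y) : \dist(x-y, P-P) \leq \delta \} \big).
\]
It is large whenever $\mu$ gives a lot of mass to the translates by $P$ of a small set.

\begin{lma} \label{cs}
If $P$ is an arithmetic cuboid, $Y \subseteq \rd$ is non-empty and compact, and $\delta>0$, then
\[
\En_\mu(P,\delta) \geq \frac{\mu(P+Y)^2}{N_\delta(Y)}.
\]
\end{lma}

\begin{proof}
Cover $Y$ by closed sets $U_1, \dots, U_M$ of diameter at most $\delta$, where $M = N_\delta(Y)$. Partition $P+Y$ into Borel sets $V_j \subseteq P+U_j$. If $x,y \in V_j$, then $\dist(x-y,P-P) \leq \delta$. Therefore $\En_\mu(P,\delta) \geq \sum_j \mu(V_j)^2$, and the result follows from the Cauchy--Schwarz inequality.
\end{proof}

We can now give our main definition.

\begin{defn} \label{flat}
Let $\gamma \geq 0$ and $s, \beta>0$. We say $\mu$ is \textbf{arithmetically $(\gamma,s,\beta)$-flat} if there are scales $\rho_k \in (0,1)$ with $\rho_k \to 0$, and arithmetic cuboids $P_k$ of rank at most $\beta \log(1/\rho_k)$, such that
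\[
\En_\mu(P_k,\delta) \gtrsim \rho_k^{2\gamma} \, (\delta/\rho_k)^s
\]
for all $k$ and all $0<\delta \leq \rho_k$.
\end{defn}

By Lemma \ref{cs}, the model case is that $\mu(P_k+Y_k) \gtrsim \rho_k^\gamma$, where $Y_k$ is a copy of a fixed $s$-dimensional set scaled by $\rho_k$. If $P_k$ were a single point and $\gamma<d$, then the results of \cite[Section 2.4]{fraser} would give $\fd \mu \leq 2\gamma$. We will show that a measure with Fourier dimension very close to $s$ obeys nearly the same bound, even though $P_k$ may have polynomially many points in $1/\rho_k$. When $2\gamma<s$ there can therefore be no such measure.

\subsection{A Knapp example for arithmetic cuboids}

In a Knapp example one tests the Fourier transform on the dual cuboid, that is, on frequencies whose characters are nearly constant on the original cuboid. The dual of an arithmetic cuboid is the Bohr set of those $\xi$ for which every $\xi \cdot v_j$ is close to an integer. Two difficulties arise. First, the contribution of the flat part of $\mu$ might be cancelled by the rest of $\mu$, an issue discussed at length in \cite[Section 2.4]{fraser}. Second, the part of the Bohr set inside a large ball might be concentrated near the origin, where Fourier decay is of no help.

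We deal with the first difficulty by replacing the Bohr set with a Riesz product whose Fourier coefficients are positive, as in Wiener's majorant principle, see \cite[Chapter 7]{montgomery}. We deal with the second by letting the Bohr set choose the radius of the ball, in the spirit of Bourgain's regular Bohr sets \cite{bourgain}. This is why the next result only gives information at \emph{some} scale in a specified range.

\begin{thm} \label{knapp}
Let $0<t<s<d$ and suppose $|\widehat{\mu}(\xi)|^2 \leq C|\xi|^{-t}$ for all $\xi \neq 0$. Let $P$ be an arithmetic cuboid of rank $n$ and let $u, \rho>0$. Then there exists $\delta$ with
\[
\rho \, \exp\left( - \frac{2n}{u(d-s)} \right) \leq \delta \leq \rho
\]
such that
\[
\En_\mu(P,\delta) \lesssim e^{un} \delta^t.
\]
The implicit constant depends only on $C$, $s$ and $t$.
\end{thm}

\begin{proof}
Consider the Poisson kernel
\[
\Phi(\theta) = \sum_{l \in \mathbb{Z}} e^{-u|l|} e^{2\pi i l \theta} = \frac{1-e^{-2u}}{|1-e^{-u}e^{2\pi i \theta}|^2},
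\]
which satisfies
\[
0 < \Phi(\theta) \leq \Phi(0) = 1+\frac{2}{e^u-1} \leq e^{2/u}.
\]
Let $v_1, \dots, v_n$ be the generators of $P$. For $l \in \mathbb{Z}^n$ write $v(l) = \sum_j l_jv_j$ and $|l|_1 = \sum_j |l_j|$, and define
\[
W(\xi) = \prod_{j=1}^n \Phi(\xi \cdot v_j) = \sum_{l \in \mathbb{Z}^n} e^{-u|l|_1} e^{2\pi i \xi \cdot v(l)}.
\]
For $\lambda>0$ and $z \in \rd$ let
\begin{equation} \label{Fdef}
F_\lambda(z) = \int_{\rd} e^{-2\pi i \xi \cdot z} \, W(\xi) \, e^{-\pi |\xi|^2/\lambda^2} \, d\xi.
\end{equation}
The series for $W$ converges absolutely, and integrating term by term gives
\begin{equation} \label{Fsum}
F_\lambda(z) = \lambda^d \sum_{l \in \mathbb{Z}^n} e^{-u|l|_1} e^{-\pi \lambda^2 |z-v(l)|^2} > 0.
\end{equation}
Keeping only the term $l=0$ in \eqref{Fsum}, and using $W \leq e^{2n/u}$ in \eqref{Fdef}, we get
\begin{equation} \label{Fzero}
\lambda^d \leq F_\lambda(0) \leq e^{2n/u} \lambda^d.
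\end{equation}

We first claim that
\begin{equation} \label{Flower}
F_\lambda(z) \geq e^{-un-\pi} F_\lambda(0) \qquad \text{whenever } \dist(z,P-P) \leq 1/\lambda.
\end{equation}
Such a $z$ can be written as $v(l')+y$ with $l' \in \{-1,0,1\}^n$ and $|y| \leq 1/\lambda$. Replacing $l$ by $l+l'$ in \eqref{Fsum} and using $|l+l'|_1 \leq |l|_1+n$ shows that $F_\lambda(z) \geq e^{-un}F_\lambda(y)$. Averaging the terms $l$ and $-l$ gives
\[
F_\lambda(y) = e^{-\pi \lambda^2|y|^2} \lambda^d \sum_{l \in \mathbb{Z}^n} e^{-u|l|_1} e^{-\pi \lambda^2 |v(l)|^2} \cosh\big(2\pi \lambda^2 y \cdot v(l)\big) \geq e^{-\pi}F_\lambda(0),
\]
which proves \eqref{Flower}.

Next we choose the scale. Let
\[
R_0 = \rho^{-1} \exp\left( \frac{2n}{u(d-s)} \right).
\]
The function $\lambda \mapsto \lambda^{-s}F_\lambda(0)$ is positive and continuous on $(0,R_0]$, and it tends to zero as $\lambda \to 0$ by \eqref{Fzero} since $s<d$. It therefore attains its maximum at some $R \in (0,R_0]$, and
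\begin{equation} \label{regular}
F_\lambda(0) \leq (\lambda/R)^s F_R(0) \qquad \text{for all } 0<\lambda \leq R_0.
\end{equation}
Taking $\lambda = R_0$ and applying \eqref{Fzero} to both sides gives $R_0^{d-s} \leq e^{2n/u}R^{d-s}$, that is, $R \geq 1/\rho$. Hence $\delta = 1/R$ lies in the required range.

Finally, we estimate the energy. By a change of variables there is a constant $c_t>0$ such that
\[
|\xi|^{-t} = c_t \int_0^\infty e^{-\pi |\xi|^2/\lambda^2} \lambda^{-t-1} \, d\lambda
\]
for all $\xi \neq 0$. Since $F_R$ and $W$ are positive,
\begin{align*}
e^{-un-\pi} F_R(0) \, \En_\mu(P,\delta) &\leq \iint F_R(x-y) \, d\mu(x) \, d\mu(y) \qquad \text{(by \eqref{Flower})} \\
&= \int |\widehat{\mu}(\xi)|^2 \, W(\xi) \, e^{-\pi|\xi|^2/R^2} \, d\xi \qquad \text{(by \eqref{Fdef})} \\
&\leq C c_t \int_0^\infty \int W(\xi) \, e^{-\pi|\xi|^2/\lambda^2} e^{-\pi|\xi|^2/R^2} \, d\xi \ \lambda^{-t-1} \, d\lambda \\
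&\leq C c_t \left( \int_0^R F_\lambda(0) \, \lambda^{-t-1} \, d\lambda + F_R(0) \int_R^\infty \lambda^{-t-1} \, d\lambda \right) \\
&\leq C c_t \left( \frac{1}{s-t} + \frac{1}{t} \right) F_R(0) \, R^{-t} \qquad \text{(by \eqref{regular})}.
\end{align*}
Dividing by $F_R(0)$ completes the proof.
\end{proof}

The number $F_R(0)$ records the approximate relations between the generators, about which we know nothing. The proof works because it appears on both sides and cancels.

\subsection{Bounding the Fourier dimension}

In Theorem \ref{knapp} we can make the loss $e^{un}$ small by taking $u$ small, at the price of a longer range of scales. This price is only paid in proportion to the difference between $s$ and the decay exponent $t$. Balancing the two effects gives our general obstruction.

\begin{thm} \label{obstruction}
Let $\mu$ be an arithmetically $(\gamma,s,\beta)$-flat measure on $\rd$ with $2\gamma<s<d$. Then $\fd \mu \leq s - \eta(\gamma,s,\beta)$, where
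\[
\eta(\gamma,s,\beta) = \min\left\{ \frac{s-2\gamma}{2}, \ \frac{(d-s)(s-2\gamma)^2}{32\beta^2} \right\} > 0.
\]
\end{thm}

\begin{proof}
Write $\eta = \eta(\gamma,s,\beta)$ and suppose that $\fd \mu > s-\eta$. Choose $t$ with
\[
0< s-\eta < t < \min\{s, \fd \mu\}
\]
and let $u = \sqrt{2(s-t)/(d-s)}$. Let $\rho_k$ and $P_k$ be as in Definition \ref{flat} and let $n_k \leq \beta \log(1/\rho_k)$ be the rank of $P_k$. Apply Theorem \ref{knapp} to $P_k$ and $\rho_k$, and call the resulting scale $\delta_k$. Then
\[
\rho_k^{2\gamma} (\delta_k/\rho_k)^s \lesssim \En_\mu(P_k,\delta_k) \lesssim e^{un_k}\delta_k^t
\]
with constants independent of $k$. Rearranging and using the lower bound for $\delta_k$,
\[
\rho_k^{2\gamma-t} \lesssim e^{un_k} (\rho_k/\delta_k)^{s-t} \leq \exp\left( un_k + \frac{2n_k(s-t)}{u(d-s)} \right) = e^{2un_k} \leq \rho_k^{-2u\beta}.
\]
Since $\rho_k \to 0$, it follows that
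\[
t-2\gamma \leq 2u\beta < \beta \sqrt{\frac{8\eta}{d-s}} \leq \frac{s-2\gamma}{2}.
\]
But $t-2\gamma > s-\eta-2\gamma \geq (s-2\gamma)/2$, which is a contradiction.
\end{proof}

Note that $\eta$ is continuous in its arguments and does not depend on the implicit constant in Definition \ref{flat}. This uniformity will let us pass from measures to sets.

\section{Background on iterated function systems} \label{sec:background}

Let $\I = \{1, \dots, N\}$. An \emph{affine iterated function system} (IFS) is a family of maps
\[
S_i(x) = A_ix+b_i \qquad (i \in \I)
\]
on $\rd$, where the $A_i$ are invertible matrices with
\[
r := \max_{i \in \I} \|A_i\| < 1.
\]
Exactly one non-empty compact set $X$ satisfies $X = \bigcup_i S_i(X)$, and it is called the \emph{attractor}. If each $A_i$ is a positive multiple of an orthogonal matrix $O_i$, then the maps are similarities and $X$ is a \emph{self-similar set}. In this case a measure with $\mu = \sum_i p_i \, \mu \circ S_i^{-1}$ for some probability vector $(p_i)$ is a \emph{self-similar measure}. An IFS of similarities is \emph{homogeneous} if all the $A_i$ are equal. It satisfies the \emph{open set condition} if there is a non-empty bounded open set $U$ whose images $S_i(U)$ are disjoint subsets of $U$. If both hold, then $\hd X = \log N/\log(1/r)$.

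For a word $\bi = (i_1, \dots, i_n) \in \I^n$ we write $S_\bi = S_{i_1} \circ \cdots \circ S_{i_n}$, $A_\bi = A_{i_1} \cdots A_{i_n}$ and $p_\bi = p_{i_1} \cdots p_{i_n}$. Let $\sigma$ be the left shift on $\I^{\mathbb{N}}$, let $\omega|_n$ be the first $n$ letters of $\omega \in \I^{\mathbb{N}}$, and let $\Pi(\omega) = \lim_n S_{\omega|_n}(0)$, so that $\Pi(\omega) = S_{\omega|_n}(\Pi(\sigma^n \omega))$. By an \emph{ergodic measure} for the IFS we mean a measure $\nu \circ \Pi^{-1}$, where $\nu$ is a $\sigma$-invariant ergodic probability measure. Self-similar measures are examples.

We will use the following three published results. None of them needs a separation condition.
\begin{enumerate}
\item[(F1)] (Falconer \cite{falconer}.) Every self-similar set satisfies $\hd X = \ubd X$.
\item[(F2)] (Feng--Hu \cite{fenghu} for similarities, Feng \cite{feng} in general.) If $\mu$ is an ergodic measure for an affine IFS, then $\log \mu(B(x,\delta))/\log \delta \to \hd \mu$ as $\delta \to 0$, for $\mu$ almost all $x$.
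\item[(F3)] (Peres--Solomyak \cite{peressolomyak}.) If $\mu$ is a self-similar measure, then the correlation dimension
\[
\lim_{\delta \to 0} \frac{\log (\mu \times \mu)(\{(x,y) : |x-y| \leq \delta\})}{\log \delta}
\]
exists. By the Fourier formula for energy integrals, it equals $\sd \mu$ when $\sd \mu<d$.
\end{enumerate}

The only feature of the IFS which matters for us is the number of different linear parts that it generates. Let
\[
K_L = \#\{A_\bi : \bi \in \I^L\} \qquad \text{and} \qquad \gamma_L = \frac{\log K_L}{L \log(1/r)}.
\]
Since $K_{L+L'} \leq K_LK_{L'}$, the limit $\gamma_* = \lim_{L \to \infty} \gamma_L$ exists. We call it the \emph{growth exponent} of the IFS.

\begin{lma} \label{growth}
The growth exponent is zero in each of the following cases.
\begin{enumerate}
\item The matrices $A_i$ commute.
\item The maps are similarities and $d \leq 2$.
\item The maps are similarities and the group generated by the $O_i$ is virtually abelian, that is, it has an abelian subgroup of finite index.
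\end{enumerate}
\end{lma}

\begin{proof}
It is enough to show that $K_L$ grows at most polynomially. In case (1), $A_\bi$ only depends on how often each letter occurs in $\bi$, and so $K_L \leq (L+1)^N$. This includes $d=1$. If $d=2$, identify the plane with $\mathbb{C}$, so that $A_i$ is either $z \mapsto a_iz$ or $z \mapsto a_i\overline{z}$. Then $A_\bi$ is $z \mapsto az$ or $z \mapsto a\overline{z}$, where $a$ is a product of $L$ of the numbers $a_i, \overline{a_i}$. Hence $K_L \leq 2(L+1)^{2N}$. In case (3) there are at most $(L+1)^N$ possible contraction ratios, and there are polynomially many possible orthogonal parts because finitely generated virtually abelian groups have polynomial growth.
\end{proof}

\section{Arithmetic flatness from self-similarity}

\subsection{Grouping cylinders}

In the homogeneous case, with common linear part $A$, we have
\[
S_\bi(0) = b_{i_1} + Ab_{i_2} + \cdots + A^{k-1}b_{i_k}
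\]
and so all $N^k$ cylinders of level $k$ are translates of each other along one arithmetic cuboid of rank $kN$. In general it is not enough to collect the words with a given linear part, since their translations may involve too many generators. Instead we fix the linear part of every block of $L$ consecutive letters. Sorting words in this way is a familiar device in dimension theory, see \cite{peresshmerkin, gssy}. Let
\[
\beta_L = \frac{N^L}{L\log(1/r)}.
\]

\begin{lma} \label{grouping}
Let $k,L \geq 1$ and $\rho_k = r^{kL}$. Then $\I^{kL}$ can be partitioned into at most $\rho_k^{-\gamma_L}$ classes with the following property. For each class $T$ there are a matrix $A_T$ with $\|A_T\| \leq \rho_k$ and an arithmetic cuboid $P_T$ of rank $\beta_L\log(1/\rho_k)$ such that
\[
A_\bi = A_T \qquad \text{and} \qquad S_\bi(0) \in P_T \qquad \text{for all } \bi \in T.
\]
\end{lma}

\begin{proof}
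Write $\bi \in \I^{kL}$ as a concatenation of blocks $\bi_1, \dots, \bi_k \in \I^L$, and put two words in the same class if they have the same sequence $(A_{\bi_1}, \dots, A_{\bi_k})$. There are at most $K_L^k = \rho_k^{-\gamma_L}$ classes. Let $T$ be the class with sequence $(B_1, \dots, B_k)$ and let $A_T = B_1 \cdots B_k$. For $\bi \in T$ we have $A_\bi = A_T$ and
\[
S_\bi(0) = \sum_{m=1}^k B_1 \cdots B_{m-1} S_{\bi_m}(0).
\]
This is a subset sum of the vectors $B_1 \cdots B_{m-1}S_\bj(0)$ with $1 \leq m \leq k$ and $\bj \in \I^L$. These vectors depend only on $T$, and there are $kN^L = \beta_L\log(1/\rho_k)$ of them.
\end{proof}

The constant $\beta_L$ is very large, but Theorem \ref{obstruction} gives a positive gap for every finite $\beta$.

\subsection{Self-similar sets}

We only use one of the two inclusions in the definition of the attractor, and so we state the result in that generality.

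\begin{thm} \label{sets}
Let $\{S_i\}_{i \in \I}$ be an affine IFS on $\rd$ with growth exponent $\gamma_*$, and let $X$ be a non-empty compact set with $X \subseteq \bigcup_i S_i(X)$. If $2\gamma_*<\ubd X<d$, then
\[
\fd X < \ubd X.
\]
\end{thm}

\begin{proof}
Let $s = \ubd X$ and fix $L$ with $2\gamma_L<s$. Let $\mu$ be any measure on $X$ and let $s' \in (s,d)$. For $k \geq 1$, iterating the assumed inclusion and applying Lemma \ref{grouping} gives
\[
X \subseteq \bigcup_{\bi \in \I^{kL}} S_\bi(X) \subseteq \bigcup_T \, (P_T+A_TX).
\]
Hence some class $T$ satisfies $\mu(P_T+A_TX) \geq \rho_k^{\gamma_L}$. Since $\|A_T\| \leq \rho_k$, for all $0<\delta \leq \rho_k$ we have
\[
N_\delta(A_TX) \leq N_{\delta/\rho_k}(X) \lesssim (\rho_k/\delta)^{s'}.
\]
By Lemma \ref{cs},
\[
\En_\mu(P_T,\delta) \gtrsim \rho_k^{2\gamma_L}(\delta/\rho_k)^{s'},
\]
and so $\mu$ is arithmetically $(\gamma_L,s',\beta_L)$-flat. Applying Theorem \ref{obstruction} and letting $s' \searrow s$ gives
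\[
\fd \mu \leq s-\eta(\gamma_L,s,\beta_L).
\]
The right hand side is less than $s$ and does not depend on $\mu$, as required.
\end{proof}

Our main result now follows from Theorem \ref{sets}, Lemma \ref{growth} and (F1).

\begin{cor} \label{main}
Let $X \subseteq \rd$ be a self-similar set with $0<\hd X<d$. Suppose that $d \leq 2$ or, more generally, that the orthogonal parts of the defining maps generate a virtually abelian group. Then
\[
\fd X<\hd X,
\]
and so $X$ is not Salem.
\end{cor}

When $d \leq 2$, the bound $K_L \leq 2(L+1)^{2N}$ shows that the gap is bounded below in terms of $d$, $N$, $r$ and $\hd X$ only. When $d=3$, the corollary applies unless the closure of the group generated by the $O_i$ contains $SO(3)$, since every proper closed connected subgroup of $SO(3)$ is abelian.

Theorem \ref{sets} also covers some systems with large rotation groups. Suppose that $N$ similarities of $\rd$ have a common contraction ratio, satisfy the open set condition, and have fewer than $\sqrt{N}$ distinct orthogonal parts. Then $2\gamma_* \leq 2\gamma_1<\hd X$, and so the attractor is not Salem if its dimension is less than $d$, whatever the orthogonal parts are.

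\subsection{Self-similar and ergodic measures}

An ergodic measure can have smaller dimension than its support, and so Theorem \ref{sets} does not by itself prevent such a measure from being Salem. However, the same argument applies once $X$ is replaced by a set of typical points. For self-similar measures we can even separate the Fourier dimension from the Sobolev dimension.

\begin{thm} \label{measures}
Let $\{S_i\}_{i \in \I}$ be an affine IFS on $\rd$ with growth exponent $\gamma_*$.
\begin{enumerate}
\item If $\mu$ is an ergodic measure with $2\gamma_*<\hd \mu<d$, then $\fd \mu<\hd \mu$.
\item If the maps are similarities and $\mu$ is a self-similar measure with $2\gamma_*<\sd \mu<d$, then $\fd \mu<\sd \mu$.
\end{enumerate}
In particular, in each case of Lemma \ref{growth}, no ergodic measure with $0<\hd \mu<d$ is Salem.
\end{thm}

\begin{proof}
Let $s = \hd \mu$ in case (1) and $s = \sd \mu$ in case (2). Fix $L$ with $2\gamma_L<s$ and let $s' \in (s,d)$. As in the proof of Theorem \ref{sets}, it suffices to show that $\mu$ is arithmetically $(\gamma_L,s',\beta_L)$-flat. We use the notation of Lemma \ref{grouping}.

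For (1), write $\mu = \nu \circ \Pi^{-1}$. By (F2) there is $\delta_0>0$ such that the set
\[
Y_0 = \{x : \mu(B(x,\delta)) \geq \delta^{s'} \text{ for all } 0<\delta \leq \delta_0\}
\]
has measure at least $1/2$. Any collection of disjoint balls of radius $\delta \leq \delta_0$ centred in $Y_0$ has at most $\delta^{-s'}$ members. Therefore the closure $Y$ of $Y_0$ satisfies $N_\delta(Y) \lesssim \delta^{-s'}$ for $\delta \in (0,1]$. Since $\nu$ is invariant, the set of $\omega$ with $\Pi(\sigma^{kL}\omega) \in Y$ has $\nu$-measure at least $1/2$ for every $k$. Hence there is a class $T$ such that
\[
\nu\big(\{\omega : \omega|_{kL} \in T \text{ and } \Pi(\sigma^{kL}\omega) \in Y\}\big) \geq \rho_k^{\gamma_L}/2.
\]
Each such $\omega$ has $\Pi(\omega) \in P_T+A_TY$, and so $\mu(P_T+A_TY) \geq \rho_k^{\gamma_L}/2$. Since $N_\delta(A_TY) \lesssim (\rho_k/\delta)^{s'}$ for $\delta \leq \rho_k$, the required flatness follows from Lemma \ref{cs}.

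For (2), choose a class $T$ with $\sum_{\bi \in T}p_\bi \geq \rho_k^{\gamma_L}$ and note that $\mu \geq \sum_{\bi \in T}p_\bi \, \mu \circ S_\bi^{-1}$. If $\bi,\bj \in T$ and $|x-y| \leq \delta/\rho_k$, then
\[
S_\bi(x)-S_\bj(y) = S_\bi(0)-S_\bj(0)+A_T(x-y)
\]
lies within $\delta$ of $P_T-P_T$. Therefore, for all $0<\delta \leq \rho_k$,
\[
\En_\mu(P_T,\delta) \geq \sum_{\bi,\bj \in T} p_\bi p_\bj \, (\mu \times \mu)\big(\{(x,y) : |x-y| \leq \delta/\rho_k\}\big) \gtrsim \rho_k^{2\gamma_L}(\delta/\rho_k)^{s'}
\]
by (F3), as required.
\end{proof}

Part (1) complements the criteria in \cite[Section 5.1]{fraser}. Those allow arbitrary matrices but need inequalities between the entropy and the Lyapunov exponents. For commuting matrices, and so for instance on Bedford--McMullen carpets, we need no such inequalities.

\section{Examples and specific constructions:~the size of the gap}

\subsection{Homogeneous Moran sets}

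The gap provided by Theorem \ref{obstruction} is very small. For well separated homogeneous constructions we can do much better by using a weight $W$ adapted to the digits. This also allows the digits to change from stage to stage.

Let $D_1, D_2, \ldots$ be finite subsets of $\rd$, and write $q_k = \#D_k$ and $M_k = q_1 \cdots q_k$. For $w \in \mathcal{D}_k := D_1 \times \cdots \times D_k$, let $b_w = w_1+\cdots+w_k$. Suppose there are a constant $C$ and scales $1>\rho_1>\rho_2>\cdots$ tending to zero such that, for all $k$,
\begin{enumerate}
\item[(M1)] $\sum_{j>k} \max_{x \in D_j}|x| \leq C\rho_k$;
\item[(M2)] every ball of radius $\rho_k$ contains $b_w$ for at most $C$ words $w \in \mathcal{D}_k$.
\end{enumerate}
We then call the compact set $X = \{\sum_k x_k : x_k \in D_k\}$ a \emph{homogeneous Moran set}. Examples include central Cantor sets with varying dissection ratios. The attractor of a homogeneous IFS with the open set condition is another example, with $D_k = A^{k-1}\{b_1, \dots, b_N\}$ and $\rho_k = r^k$.

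Suppose that $2 \leq q_k \leq N$ for all $k$. Then
\begin{equation} \label{morandim}
\hd X = \liminf_{k \to \infty} \frac{\log M_k}{\log(1/\rho_k)}.
\end{equation}
Indeed, $X$ is covered by $M_k$ balls of radius $C\rho_k$, which gives the upper bound. The equally weighted measure on $X$ gives mass $\lesssim 1/M_k \leq N/M_{k+1}$ to any ball with radius in $(\rho_{k+1},\rho_k]$, and so the lower bound follows from the mass distribution principle.

\begin{thm} \label{moran}
Let $X \subseteq \rd$ be a homogeneous Moran set with $2 \leq q_k \leq N$ for all $k$, and suppose that $s = \hd X \in (0,d)$. Then
\[
\fd X \leq s - \frac{s(d-s)}{d} \cdot \frac{\log(2-1/N)}{\log N}.
\]
In particular, $X$ is not Salem.
\end{thm}

\begin{proof}
Let $\mu$ be a measure on $X$ with $|\widehat{\mu}(\xi)|^2 \lesssim |\xi|^{-t}$, where $0<t \leq s$, and fix $0<\theta<(d-s)/d$. Let $n \to \infty$ along a sequence which realises the lower limit in \eqref{morandim}, and put $R = 1/\rho_n$, so that $M_n = R^{s+o(1)}$. Let $k<n$ be the largest integer with $M_k \leq M_n^\theta$. Then $k \to \infty$ and $M_k \geq M_n^\theta/N$. By \eqref{morandim}, for large $n$,
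\begin{equation} \label{lowfreq}
\rho_k^{-d} \leq M_k^{d/s+o(1)} \leq R^{d\theta+o(1)} \leq R^{d-t}.
\end{equation}
Define $F_\lambda$ by \eqref{Fdef}, but now with the weight
\[
W(\xi) = \frac{1}{M_k} \bigg| \sum_{a \in \mathcal{D}_k} e^{2\pi i \xi \cdot b_a} \bigg|^2,
\]
so that
\begin{equation} \label{Fmoran}
F_\lambda(z) = \frac{\lambda^d}{M_k} \sum_{a,a' \in \mathcal{D}_k} e^{-\pi\lambda^2|z-b_a+b_{a'}|^2}.
\end{equation}
We will estimate
\[
J = \iint F_R(x-y) \, d\mu(x) \, d\mu(y) = \int |\widehat{\mu}(\xi)|^2 \, W(\xi) \, e^{-\pi|\xi|^2/R^2} \, d\xi
\]
from above and below.

If $\lambda \geq 1/\rho_k$, then (M2) and \eqref{Fmoran} give
\[
\int_{|\xi| \leq \lambda} W(\xi) \, d\xi \leq e^{\pi}F_\lambda(0) \lesssim \lambda^d.
\]
Split frequency space into the ball $|\xi| \leq 1/\rho_k$ and the annuli $\lambda<|\xi| \leq 2\lambda$, where $\lambda = 2^j/\rho_k$ and $j \geq 0$. Using $t<d$ and \eqref{lowfreq}, we get
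\begin{equation} \label{Jupper}
J \lesssim \rho_k^{-d} + \sum_\lambda \lambda^{d-t}e^{-\pi\lambda^2/R^2} \lesssim R^{d-t}.
\end{equation}

For the lower bound, use (M1) to partition $X$ into Borel sets $X_w$, indexed by $w \in \mathcal{D}_n$, whose points are within $C/R$ of $b_w$. Let $m_w = \mu(X_w)$. Suppose that $x \in X_w$ and $y \in X_{w'}$, where $w_j = w_j'$ for all $k<j \leq n$. Consider the pairs $a,a' \in \mathcal{D}_k$ such that, for each $j \leq k$,
\[
(a_j,a_j') = (w_j,w_j') \ \text{ if } w_j \neq w_j', \qquad \text{and} \qquad a_j = a_j' \ \text{ if } w_j = w_j'.
\]
Each such pair satisfies $b_a-b_{a'} = b_w-b_{w'}$ and hence $|x-y-b_a+b_{a'}| \leq 2C/R$. The number of such pairs is the product of the $q_j$ over those $j \leq k$ with $w_j = w_j'$. It follows from \eqref{Fmoran} that, for \emph{all} $w,w' \in \mathcal{D}_n$, $x \in X_w$ and $y \in X_{w'}$,
\[
F_R(x-y) \gtrsim R^d \prod_{j=1}^n H_j(w_j,w_j').
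\]
Here $H_j$ is the identity matrix for $j>k$, and for $j \leq k$ it is the $q_j \times q_j$ matrix with diagonal entries $1$ and all other entries $1/q_j$.

For $j \leq k$, the matrix $H_j$ has eigenvalue $2-1/q_j$ on constant vectors and eigenvalue $1-1/q_j$ on their orthogonal complement. The tensor product $H = H_1 \otimes \cdots \otimes H_n$ is therefore positive definite, and constant vectors are eigenvectors with eigenvalue $\prod_{j \leq k}(2-1/q_j)$. The projection of the probability vector $(m_w)$ onto the constant vectors has squared norm $1/M_n$, and so
\[
J \gtrsim R^d \sum_{w,w'} H(w,w') \, m_w m_{w'} \geq \frac{R^d}{M_n} \prod_{j=1}^k (2-1/q_j).
\]
Let $c = \log(2-1/N)/\log N$. The function $y \mapsto \log(2-e^{-y})$ is concave on $[0,\infty)$ and vanishes at zero, which implies that $2-1/q_j \geq q_j^c$. Thus
\[
J \gtrsim R^d M_k^c/M_n \gtrsim R^d M_n^{\theta c-1} = R^{d-s+s\theta c+o(1)}.
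\]
Comparing this with \eqref{Jupper} gives $t \leq s-s\theta c$. Letting $\theta \nearrow (d-s)/d$ completes the proof.
\end{proof}

\subsection{Typical translations}

We now show that the gap cannot be bounded below independently of the number of maps. The proof uses Salem's method of high moments \cite{salem}. Salem chose a new random contraction ratio at each stage, which destroys self-similarity. We choose the translations at random once and for all.

\begin{thm} \label{typical}
Let $N \geq 2$ and $m \geq 1$ be integers and let $0<r \leq 1/(2m+1)$. For $b = (b_1, \dots, b_N) \in (\rd)^N$, let $\mu_b$ be the equally weighted self-similar measure for the maps $x \mapsto rx+b_i$. Then, for Lebesgue almost all $b$,
\[
\fd \mu_b \geq \frac{\log N-\log m}{\log(1/r)} - \frac{d}{m}.
\]
\end{thm}

\begin{proof}
Let $\alpha = \log(N/m)/\log(1/r)$. We may assume that $\alpha>d/m$. Let $g = |\phi|^2$, where $\|\phi\|_2 = 1$ and $\widehat{\phi}$ is smooth and supported in $B(0,1/2)$. Then $g$ is a probability density and $\widehat{g}$ is supported in $B(0,1)$. Moreover, $g$ is real analytic and so positive almost everywhere. It therefore suffices to prove the bound almost surely when $b_1, \dots, b_N$ are independent with density $g$.

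We have
\[
\widehat{\mu_b}(\xi) = \prod_{j=0}^\infty \psi(r^j\xi), \qquad \text{where} \qquad \psi(\xi) = \frac{1}{N}\sum_{l=1}^N e^{-2\pi i \xi \cdot b_l}.
\]
Let $n \geq 1$ and $|\xi| \geq r^{-n}$. Discarding the factors with $j \geq n$ and expanding the others gives
\[
\mathbb{E} \, |\widehat{\mu_b}(\xi)|^{2m} \leq \mathbb{E} \prod_{j=0}^{n-1}|\psi(r^j\xi)|^{2m} = N^{-2mn} \sum \ \prod_{l=1}^N \widehat{g}\bigg( \xi \sum_{j=0}^{n-1} c_{l,j}r^j \bigg).
\]
The outer sum runs over all ways of choosing two $m$-tuples of letters for each $j<n$, and $c_{l,j} \in [-m,m]$ is the number of occurrences of $l$ in the first tuple for $j$ minus the number in the second. Suppose that, for some $l$, not all of the $c_{l,j}$ vanish. Considering the first which does not, we get
\[
\bigg| \xi \sum_{j=0}^{n-1} c_{l,j}r^j \bigg| \geq r^{-n} \, r^{n-1} \left( 1-\frac{mr}{1-r} \right) \geq \frac{1}{2r}>1,
\]
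and so the corresponding term is zero. In the remaining terms, the second tuple is a permutation of the first for every $j$. There are at most $(m! \, N^m)^n$ such terms and each is equal to 1. Hence
\[
\mathbb{E} \, |\widehat{\mu_b}(\xi)|^{2m} \leq (m/N)^{mn} = r^{\alpha mn}.
\]
Taking $n$ as large as possible, we conclude that $\mathbb{E} \, |\widehat{\mu_b}(\xi)|^{2m} \lesssim (1+|\xi|)^{-\alpha m}$ for all $\xi$.

Let $0<t<\alpha-d/m$ and $h(\xi) = (1+|\xi|)^{t/2}|\widehat{\mu_b}(\xi)|$. By Fubini's theorem, $h \in L^{2m}(\rd)$ almost surely. Fix $b$ for which this holds, and let $\chi$ be a smooth compactly supported function equal to 1 on the support of $\mu_b$. Then $\widehat{\mu_b} = \widehat{\mu_b} \ast \widehat{\chi}$, and so
\[
h(\xi) \leq \int h(\xi-\zeta) \, (1+|\zeta|)^{t/2}|\widehat{\chi}(\zeta)| \, d\zeta.
\]
By H\"older's inequality $h$ is bounded, which means that $\fd \mu_b \geq t$. Letting $t \nearrow \alpha-d/m$ along a sequence completes the proof.
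\end{proof}

Theorems \ref{moran} and \ref{typical} nearly match.

\begin{cor} \label{gap}
Fix $0<s<d$. Let $\Delta(N)$ be the infimum of $\hd X-\fd X$ over all self-similar sets $X \subseteq \rd$ of dimension $s$ generated by a homogeneous IFS of $N$ maps with the open set condition. Then, as $N \to \infty$,
\[
\left( \frac{s(d-s)\log 2}{d}-o(1) \right) \frac{1}{\log N} \leq \Delta(N) \leq \big(s+o(1)\big) \frac{\log\log N}{\log N}.
\]
In particular, there are self-similar sets of Hausdorff dimension $s$ whose Fourier dimension is arbitrarily close to $s$.
\end{cor}

\begin{proof}
The lower bound follows from Theorem \ref{moran}. For the upper bound, let $r = N^{-1/s}$ and $m = \lceil \log N \rceil$, so that $r \leq 1/(2m+1)$ for large $N$. Since $Nr^d \to 0$, for large $N$ we can place $N$ disjoint closed cubes $b_i+[0,r]^d$ inside $(0,1)^d$. This is an open condition on $b$ which implies the open set condition, and so we may also assume that $b$ satisfies the conclusion of Theorem \ref{typical}. The attractor then has Hausdorff dimension $s$ and Fourier dimension at least $s-s\log m/\log N-d/m$.
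\end{proof}

\subsection{The role of the assumptions} \label{sec:limits}

Our first example shows that Corollary \ref{main} depends on the IFS being finite.

\begin{example}
Let $s \in (0,1)$ and, for all large $j$, let $N_j = 2^{j^2}$ and $r_j = 2^{-(j^2+j)/s}$. Then $N_jr_j<2^{-j-1}$. By Theorem \ref{typical} with $m=j$, we can choose $N_j$ similarities of ratio $r_j$ which map $[0,1]$ to disjoint subintervals of $(2^{-j-1},2^{-j})$, in such a way that the attractors $X_j$ satisfy $\fd X_j \to s$. Together these maps form a countably infinite IFS. Its limit set contains every $X_j$, and has Hausdorff dimension at most $s$ because $\sum_j N_jr_j^s = \sum_j 2^{-j} \leq 1$. The limit set is therefore a Salem set of dimension $s$.
\end{example}

Our second example shows that Theorem \ref{sets} is false without some assumption on the growth exponent.

\begin{example}
The arc $\{(x,x^2) : 0 \leq x \leq 1\}$ has non-vanishing curvature and so is a Salem set of dimension 1 in the plane. It is also the attractor of the affine contractions
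\[
(x,y) \mapsto \left( \frac{x}{2}, \frac{y}{4} \right) \qquad \text{and} \qquad (x,y) \mapsto \left( \frac{x+1}{2}, \frac{y+2x+1}{4} \right).
\]
Here $K_L = 2^L$, since no two cylinders of the same level are translates of each other.
\end{example}

Two questions remain open. First, when $d \geq 3$ the rotations of a self-similar system can generate a free group, and then again no two cylinders of the same level need be translates. Our method says nothing about such sets, and the previous example suggests that some of them might be Salem. Second, the choice of scale in Theorem \ref{knapp} needs $s<d$, and we do not know whether a self-similar set of dimension $d$ and Lebesgue measure zero can be Salem.

\end{document}
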